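\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbf A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\disc}{disc}
\renewcommand{\leq}{\leqslant}
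\renewcommand{\geq}{\geqslant}

\title[Weak approximation for cubic hypersurfaces]{Optimal quantitative weak approximation for cubic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\subseteq\PP^n$ be any smooth cubic hypersurface over $\Q$ with $n\geq 300$. We determine the least $\kappa$ such that every adelic ball of level $Q$ in $X$ contains a rational point of height at most $Q^{\kappa+o(1)}$. It equals $3$ if $X$ has a rational Eckardt point. Otherwise it equals $7/3$ if the cubic form splits off an elliptic curve of positive rank, and $2$ in all remaining cases.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article asks how large the height must be before the rational points of a cubic hypersurface reach every adelic neighbourhood of a given size. Let $F\in\Z[x_0,\ldots,x_n]$ be a non-singular cubic form and let $X\subseteq\PP^n_\Q$ be the hypersurface $F=0$. For large $n$, the work of Birch \cite{Birch} and Skinner \cite{Skinner} shows that $X$ satisfies weak approximation, and that its rational points equidistribute in $X(\A)$ in the sense of Peyre \cite{Peyre}. These statements concern a fixed neighbourhood.

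For quadrics the problem of shrinking neighbourhoods was solved by Huang, Schindler and Shute \cite{HSS}. On a smooth quadric of dimension at least three, the points of height at most $B$ equidistribute in neighbourhoods of level $Q$ once $B\geq Q^{2+\eps}$, and the exponent $2$ is best possible. We find the best exponent for every smooth cubic hypersurface of large dimension. In contrast with quadrics, the answer depends on global arithmetic: it can be decided by the Mordell--Weil rank of an elliptic curve lying on $X$.

\subsection{Main result for the projective cubic}
Let $\|\cdot\|_v$ be the Euclidean norm for $v=\infty$ and the maximum norm for $v=p$. We use the height and the distances
\[
H([x])=\prod_v\|x\|_v,\qquad d_v([x],[y])=\frac{\|x\wedge y\|_v}{\|x\|_v\|y\|_v}.
\]
Given $(\xi_v)\in X(\A)$, a real number $R\geq1$ and a positive integer $L$, put $r_\infty=1/R$ and $r_p=|L|_p$. We call
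\[
U=\prod_vU_v,\qquad U_v=\{P\in X(\Q_v):d_v(P,\xi_v)\leq r_v\},
\]
an \emph{adelic ball of level} $Q=LR$. It prescribes a point modulo $L$ and to real precision $1/R$. The \emph{exponent of weak approximation} $\kappa(X)$ is the infimum of those $\kappa$ for which every adelic ball of level $Q$ contains a rational point of height $O_{X,\kappa}(Q^\kappa)$.

A point of $X$ is an \emph{Eckardt point} if its tangent hyperplane cuts $X$ in a cone with vertex at that point. Suppose that, after a linear change of variables over $\Q$,
\[
F=G(x_0,x_1,x_2)+F'(x_3,\ldots,x_n).
\]
We then call the smooth plane cubic $G=x_3=\cdots=x_n=0$ a \emph{split curve} of $X$.

\begin{theorem}\label{thm:main}
Let $X\subseteq\PP^n_\Q$ be a smooth cubic hypersurface with $n\geq300$.
\begin{enumerate}
\item If $X$ has a rational Eckardt point, then $\kappa(X)=3$.
\item If $X$ has no rational Eckardt point, but has a split curve with infinitely many rational points, then $\kappa(X)=7/3$.
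\item In all other cases $\kappa(X)=2$.
\end{enumerate}
\end{theorem}

The value $7/3$ arises as follows. A rational point $x$ of a split curve becomes an Eckardt point modulo the value $L$ of the Hessian of $G$ at $x$, and $L$ can be as large as $H(x)^3$. Every point of $X$ congruent to $x$ modulo $L$ then lies on the tangent hyperplane at $x$ modulo $L^3$, up to a bounded factor. This hyperplane has height only $H(x)^2\asymp L^{2/3}$.

\begin{example}
The Fermat cubic has exponent $3$ and a general cubic has exponent $2$. Now let $F=\sum a_ix_i^3$, where the $a_i$ are distinct positive cube-free integers. There is no rational Eckardt point, and the split curves are the curves $a_ix^3+a_jy^3+a_kz^3=0$. So $\kappa(X)=7/3$ if one of them is an elliptic curve of positive rank, and $\kappa(X)=2$ otherwise. The first case occurs if $1,2,3$ are among the $a_i$. Indeed $x^3+2y^3+3z^3=0$ contains $(1:1:-1)$, and its Jacobian $x^3+y^3=6z^3$ has the point $(17:37:21)$ of infinite order.
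\end{example}

\subsection{Main counting result for the affine cone}
The upper bounds come from a statement about individual balls. For a non-zero rational linear form $c$, put
\[
\|c\|_{U,v}=\sup_{[x]\in U_v}\frac{|c(x)|_v}{\|x\|_v}\quad(v=\infty\text{ or }v\mid L),\qquad \|c\|_{U,p}=\|c\|_p\quad(p\nmid L).
\]
The product formula gives
\begin{equation}\label{eq:obstruction}
H(P)\geq\prod_v\|c\|_{U,v}^{-1}\qquad\text{for all }P\in X(\Q)\cap U\text{ with }c(P)\neq0 .
\end{equation}
Let $\lambda(U)$ be the supremum of the right-hand side over all $c$. Below this height the rational points of $U$ are trapped in a hyperplane. We show that above height $Q^2$ there is no other obstruction.

\begin{theorem}\label{thm:cone}
Let $n\geq300$ and $\eps>0$. Let $U$ be an adelic ball whose level $Q$ is large in terms of $F$ and $\eps$, and suppose that
\begin{equation}\label{eq:range}
Q^\eps\max\{Q^2,\lambda(U)\}\leq B\leq Q^4 .
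\end{equation}
Then
\[
\#\{x\in\Z^{n+1}:0<\|x\|_\infty\leq B,\ F(x)=0,\ \gcd(x,L)=1,\ [x]\in U\}\gg_{F,\eps}\frac{B^{n-2}}{Q^{n-1+\eps}} .
\]
\end{theorem}

Up to the factor $Q^\eps$, this is the order of magnitude predicted by the local densities. The bound is uniform in the centre of $U$ at every place, including the real one.

\subsection{Comparisons with the literature and further comments}
The optimal ranges in the literature mostly concern homogeneous varieties. Besides \cite{HSS}, we mention Sardari's theorem on affine quadrics \cite{Sardari} and the work of Huang and de Saxc\'e on generic real centres in flag varieties \cite{HdS}. For forms of higher degree, estimates with polynomial dependence on the neighbourhood were obtained by van Ittersum \cite{vI} and by El-Baz, Loughran and Sofos \cite{ELS}. Matsuzawa and Suzuki \cite{MS} treat small adelic balls on average over the hypersurface. For diagonal equations, a square-root threshold at a fixed real centre with non-zero coordinates appears in the work of Wright and Daemen; see \cite{Daemen}. Theorem~\ref{thm:cone} is a lower bound, whereas \cite{HSS} gives an asymptotic formula. We have not tried to optimise the number $300$.

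The difficulty is that the Hessian of $F$ may be almost degenerate at $\xi_v$, in a different way at each place. Poisson summation then produces terms larger than the expected main term. We show that their frequencies span a rational space of dimension at most $22$. Rather than estimate them, we add them to the main term, which becomes a sum of non-negative local densities over a family of parallel affine subspaces.

To bound this sum from below we need many rational vectors close to the cone $F=0$. Here we follow the geometry of numbers approach of Beresnevich \cite{Ber}. That approach relies on quantitative non-divergence \cite{BKM}. We need uniformity in the primes dividing $L$, so we give a direct argument instead.

It remains to estimate $\lambda(U)$. Smooth hyperplane sections are controlled by their discriminants, by the mechanism used in Koll\'ar's reduction theory for forms \cite{Kollar}. For singular sections we use minors of the Hessian. This leaves rational points on a curve, to which we apply Faltings' theorem \cite{Faltings} and a degree inequality that singles out the split curves. A different criterion for the splitting of a cubic form in terms of Hessian loci is given in \cite{BFP}.

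\subsection{Organisation of the article}
Section~\ref{se:setup} introduces local coordinates. In \S\ref{se:near} we count vectors near the cone, and in \S\ref{se:sums} we estimate exponential sums. These are combined in \S\ref{se:circle}. Section~\ref{se:hyper}, which is independent of \S\S\ref{se:near}--\ref{se:circle}, bounds $\lambda(U)$. The theorems are deduced in \S\ref{se:proofs}. The Appendix computes the essential approximation constant of every rational point of $X$.

\subsection{Notation and conventions}
We write $N=n+1$, $V=\Q^N$, $V_v=V\otimes\Q_v$, and $V^*$ for the dual of $V$. The height of a subspace is that of its Pl\"ucker vector, and heights of algebraic points are absolute. Put $S=\{\infty\}\cup\{p:p\mid L\}$.

Let $S_0$ consist of $\infty$ and the primes up to a bound that is large in terms of $F$. For quantities attached to a place $v$, we write $A\lesssim A'$ if $A\leq C_vA'$, where $C_v$ depends only on $F$ and $v$, and $C_v=1$ for $v\notin S_0$. In local statements $O(\cdot)$ has this meaning, and $\simeq$ means $\lesssim$ in both directions. Such inequalities can be multiplied over all places at a bounded cost.

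Constants in $\ll$ may depend on $F$ and $\eps$, but not on $v$. Multiplying them over $v\in S$ costs $Q^{o(1)}$. We drop the index $v$ when the place is fixed. For a polynomial $f$ on a subspace of $V_v$ with homogeneous parts $f_j$, we let $\|f_j\|$ be the supremum of $|f_j|$ on the unit ball, and put $\|f\|_r=\max_jr^j\|f_j\|$.

\section{Set-up}\label{se:setup}

\subsection{Local coordinates}
Let $M(x)$ be half the Hessian matrix of $F$, viewed as a bilinear form or as a map $V\to V^*$. It is linear in $x$. We have $M(x)y=M(y)x$, $\nabla F(x)=M(x)x$ and
\begin{equation}\label{eq:taylor}
\begin{aligned}
F(x+y)&=F(x)+\nabla F(x)y+M(x)(y,y)+F(y),\\
\nabla F(x+y)&=\nabla F(x)+2M(x)y+\nabla F(y).
\end{aligned}
\end{equation}
Since $F$ is non-singular, also modulo every $p\notin S_0$, we have
\begin{equation}\label{eq:smooth}
\|\nabla F(x)\|\simeq\|x\|^2\quad(x\in\overline{\Q}_v^{\,N}),\qquad \|F|_W\|\simeq1\quad(W\subseteq V_v,\ \dim W>N/2).
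\end{equation}
The first estimate follows from the Nullstellensatz. The second holds because a non-singular cubic form cannot vanish on such a subspace, and the Grassmannian is compact.

Call $U$ \emph{small} if $r_v$ is less than a sufficiently small constant for each $v\in S_0$. In particular $S_0\subseteq S$. We assume that $U$ is small until \S\ref{se:proofs}.

Fix $v\in S$ and represent $\xi=\xi_v$ by a vector of norm $1$. Choose $\nu\in V_v$ with $\nabla F(\xi)\nu=1$ and $\|\nu\|\lesssim1$. Adding a multiple of $\xi$, we arrange that $M(\xi)(\nu,\nu)=0$. Let $E$ be the orthogonal complement of $\langle\xi,\nu\rangle$ for $M(\xi)$, and put $q(t)=M(\xi)(t,t)$ for $t\in E$. Then $\|a\xi+t+b\nu\|\simeq\max(|a|,\|t\|,|b|)$ and
\begin{equation}\label{eq:normal}
F(a\xi+t+b\nu)=a^2b+aq(t)+F(t+b\nu).
\end{equation}
Thus $\rank M(\xi)=2+\rank q$, and $\xi$ is an Eckardt point exactly when $\rank M(\xi)=2$. Put
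\[
s=\max(r,\|q\|),\qquad \phi=q+F|_E,\qquad \eta(t)=\xi+t-\phi(t)\nu .
\]
Then $r\leq s\lesssim1$ and $\|\phi\|_r\simeq r^2s$. Moreover $F(\eta(t))=O(r^4)$ for $\|t\|\lesssim r$.

\begin{lemma}\label{le:norm}
For $v\in S$ and $c\in V_v^*$ we have
\[
\|c\|_{U,v}\simeq\|c\circ\eta\|_r\simeq\max\bigl(|c(\xi)|,\ r\|c|_E\|,\ r^2s|c(\nu)|\bigr)\gtrsim r^3\|c\|.
\]
In particular $\lambda(U)\ll Q^3$.
\end{lemma}

\begin{proof}
Only the first relation needs proof. A point of $U_v$ can be written as $\xi+t+b\nu$ with $\|t\|,|b|\lesssim r$. Then \eqref{eq:normal} gives $|b|\lesssim r^2s$, whence the upper bound. Conversely, by Hensel's lemma or the implicit function theorem, every $\eta(t)$ is within $O(r^4)$ of a zero of $F$. This gives the lower bound, since $r^4\|c\|$ is small compared with $\|c\circ\eta\|_r$.
\end{proof}

\subsection{Small values and lattice points}
We record some standard facts in a form which is uniform in the place.

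\begin{lemma}\label{le:small}
Consider non-zero polynomials of degree at most $6$ on subspaces of $V_v$.
\begin{enumerate}
\item If $t$ is uniformly distributed in the ball of radius $r$, then $|f(t)|\gtrsim\|f\|_r$ with probability at least $3/4$.
\item There is $\gamma=\gamma(N)>0$ such that, for independent $t_v$ as in \textup{(1)} and $0<\theta<1$, the probability that $\prod_{v\in S}|f_v(t_v)|/\|f_v\|_{r_v}\leq\theta$ is $\ll\theta^\gamma Q^{o(1)}$.
\item In one variable, the set where $f'\neq0$ and $|f|\leq\omega|f'|$ has measure $\ll\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Factorising in one variable and using induction on the number of variables, we find that $|f(t)|\leq\theta\|f\|_r$ has probability $\ll\theta^{2\gamma}$ for some $\gamma(N)>0$. This gives (1) for $v\in S_0$. For other $v$, count zeros modulo $p$. It also shows that $(|f(t)|/\|f\|_r)^{-\gamma}$ has bounded mean, so Markov's inequality gives (2). For (3), the partial fraction expansion of $f'/f$ shows that the set lies within $6\omega$ of the roots of $f$.
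\end{proof}

An \emph{adelic body} is a product $D=\prod D_v$, where $D_\infty\subseteq V_\infty^*$ is a symmetric convex body and the $D_p\subseteq V_p^*$ are lattices, almost all standard. By $KD$ we mean that the real component is dilated by $K$. We say that $D_v$ has \emph{axes} $d_{1,v},\ldots,d_{N,v}$ if
\[
\|c_1\wedge\cdots\wedge c_k\|\lesssim d_{1,v}\cdots d_{k,v}\qquad(c_i\in D_v,\ 1\leq k\leq N).
\]
This holds if $d_{1,v}\gtrsim\cdots\gtrsim d_{N,v}$ and every element of $D_v$ is a sum $\sum_jc^{(j)}$, where $\|c^{(j)}\|\lesssim d_{j,v}$ and $c^{(j)}$ lies in the $j$th member of a fixed complete flag.

\begin{lemma}\label{le:lattice}
If $\cC\subseteq V^*\cap D$ spans a space $\Gamma$ of dimension $k\geq1$, then
\[
H(\Gamma)\,\#\cC\ll\prod_vd_{1,v}\cdots d_{k,v}.
\]
\end{lemma}

\begin{proof}
Let $c_1,\ldots,c_k$ be a basis of the lattice $\Gamma\cap\prod_pD_p$. Its covolume is
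\[
H(\Gamma)\prod_p\|c_1\wedge\cdots\wedge c_k\|_p^{-1}.
\]
The body $D_\infty\cap\Gamma_\R$ has volume $\ll d_{1,\infty}\cdots d_{k,\infty}$. It contains $k$ independent lattice points, so the number of its lattice points is at most a constant times its volume divided by the covolume.
\end{proof}

\section{Rational vectors near the cone}\label{se:near}

In \S\S\ref{se:near}--\ref{se:circle} we assume that $n\geq300$, that $\eps$ is small in terms of $n$, that $Q$ is large, and that \eqref{eq:range} holds. In this section $W\subseteq V$ is any subspace of dimension greater than $N/2$, and all estimates are uniform in $W$.

\subsection{Construction of a neighbourhood of the cone}
For $v\in S$ put $\rho=\max(r,\|M(\xi)|_W\|)$, where the restriction is that of a quadratic form.

\begin{lemma}\label{le:generic}
The polynomial map $f(t)=\nabla F(\eta(t))|_W$ satisfies $\|f\|_r\gtrsim r\rho$.
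\end{lemma}

\begin{proof}
We may assume that $\|f\|_r\leq r\rho$. Let $z\in W_v$ with $\|z\|\leq r$. Since $f(0)=\nabla F(\xi)|_W$, formula \eqref{eq:taylor} gives $F(\xi+z)=O(r^2\rho)$. Write $\xi+z=a(\xi+t+b\nu)$, with $|a|\simeq1$ and $\|t\|,|b|\lesssim r$. By \eqref{eq:normal},
\[
F(\xi+t+b\nu)-F(\eta(t))=(b+\phi(t))(1+O(r^2)).
\]
Hence $\xi+z=a\eta(t)+O(r^2\rho)$, and so $\|\nabla F(\xi+z)|_W\|\lesssim\max(\|f\|_r,r^2\rho)$. As a polynomial in $z$, the map $\nabla F(\xi+z)|_W$ has linear part $2M(\xi)z|_W$ and quadratic part $\nabla F(z)|_W$. By \eqref{eq:smooth} its supremum is $\gtrsim r\rho$. The lemma follows because $r$ is small.
\end{proof}

From now on $t=(t_v)_{v\in S}$ is uniformly distributed in $\prod_{v\in S}\{t_v\in E_v:\|t_v\|\leq r_v\}$. Call $t_v$ \emph{generic} if $\|\nabla F(\eta(t_v))|_W\|\gtrsim r\rho$. By Lemmas~\ref{le:generic} and~\ref{le:small}(1), we can fix the implied constant so that this has probability at least $3/4$.

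Let $\delta_v=1$ for $v\notin S_0$, and let $\delta_v$ be a sufficiently small constant for $v\in S_0$. Put $\cA_\infty=[B,2B]$ and $\cA_p=\Z_p^\times$. Define
\[
K_v(t)=\{a(\eta(t_v)+t'+b\nu):a\in\cA_v,\ t'\in E,\ \|t'\|\leq\delta r^2/s,\ |b|\leq\delta r^3\},
\]
and let $\cG_v$ be the union of these sets over generic $t_v$. For $p\notin S$ put $K_p(t)=\cG_p=\Z_p^N$. Finally let $K(t)=\prod K_v(t)$ and $\cG=\prod\cG_v$.

\begin{lemma}\label{le:cell}
For $y=\eta(t_v)+t'+b\nu$ as above we have
\[
y=\xi+O(r),\qquad |F(y)|\lesssim\max(\delta,r)r^3,\qquad\|\nabla F(y)-\nabla F(\eta(t_v))\|\lesssim\delta r^2 .
\]
\end{lemma}

\begin{proof}
Put $z=t'+b\nu$ and $\eta=\eta(t_v)$. Then $\|z\|\lesssim\delta r$. Since $\|M(\xi)t'\|\lesssim s\|t'\|$, we have $\|M(\eta)z\|\lesssim\delta r^2$. Since $\|\nabla F(\eta)|_E\|\lesssim rs$, we have $|\nabla F(\eta)z|\lesssim\delta r^3$. Now apply \eqref{eq:taylor}.
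\end{proof}

The aim of this section is to prove the following bound.

\begin{theorem}\label{thm:near}
For every $z\in V(\A)$ we have $\#((V+z)\cap\cG)\gg B^NQ^{-N-1-o(1)}$.
\end{theorem}

\subsection{Short dual vectors}
For $v\in S$ and $c\in V_v^*$ put
\[
n_v(c;t)=\max\bigl(|c(\eta(t_v))|,\ r^2s^{-1}\|c|_E\|,\ r^3|c(\nu)|\bigr),
\]
and put $n_p(c;t)=\|c\|_p$ for $p\notin S$. Let $\theta=Q^{-\eps/2}$ and $\beta=Q^{\eps/2}/B$, so that
\begin{equation}\label{eq:beta}
\beta Q^2\leq\theta,\qquad\beta\lambda(U)\leq\theta .
\end{equation}
Call $t$ \emph{bad} if $\prod_vn_v(c;t)\leq\beta$ for some non-zero $c\in V^*$.

\begin{proposition}\label{prop:bad}
The probability that $t$ is bad is $\ll\theta^{\gamma'}$ for some $\gamma'=\gamma'(N)>0$.
\end{proposition}

\begin{proof}
If $t$ is bad, we can scale $c$ so that $n_p(c;t)=1$ for all $p$ and $n_\infty(c;t)\leq\beta$. Call such a vector a \emph{witness} for $t$. Put $c_\infty=c/\beta$, $c_p=c$ and $f_v=c_v\circ\eta$. At each $v\in S$ we have
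\begin{equation}\label{eq:witness}
|f_v(t_v)|\leq1,\qquad |c_v(\nu)|\leq r^{-3},\qquad\|f_v\|_r\lesssim s/r\lesssim1/r .
\end{equation}
Put
\[
m_v=\max(1,\|f_v\|_r),\qquad g_v=\max(1,r\|\nabla f_v(t_v)\|),
\]
rounded up to powers of $2$ if $v=\infty$. Then $1\leq g_v\lesssim m_v\lesssim1/r_v$. There are only $Q^{o(1)}$ possible families $(m_v,g_v)_{v\in S}$. We fix one, and consider only the witnesses that give rise to it. Write $m=\prod m_v$ and $g=\prod g_v$, so that $g\ll m\ll Q$.

\smallskip
\textbf{Step I.} By \eqref{eq:witness} and Lemma~\ref{le:norm}, the vector $c_v$ lies in a fixed body with axes $r^{-3},m_v/r,\ldots,m_v/r$. If the witnesses span a space of dimension $k\geq2$, then Lemma~\ref{le:lattice} and \eqref{eq:beta} show that their number is
\[
\ll\beta^kQ^3(mQ)^{k-1}\leq\theta^km(m/Q)^{k-2}\ll\theta^2m .
\]
Suppose that $m\leq\theta^{-1}$. Then all witnesses are proportional to a single $c$. For the corresponding bad $t$ we have
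\[
\prod_{v\in S}\frac{|c(\eta(t_v))|}{\|c\circ\eta\|_{r_v}}\ll\beta\lambda(U)\leq\theta,
\]
and Lemma~\ref{le:small}(2) finishes this case. We may therefore assume that $m>\theta^{-1}$. The witnesses then lie on $\ll1+\theta^2m\ll\theta m$ lines through the origin.

\smallskip
\textbf{Step II.} We reduce to one variable at each place. Choose random unit vectors $e_v\in E_v$. For a given $t$ and witness, Lemma~\ref{le:small}(1) shows that
\begin{equation}\label{eq:adapted}
|q(e_v)|\gtrsim\|q\|,\qquad|\nabla f_v(t_v)e_v|\gtrsim\|\nabla f_v(t_v)\|\qquad(v\in S)
\end{equation}
holds with probability at least $2^{-\#S}$. At the cost of a factor $Q^{o(1)}$, we may thus fix $(e_v)$ and keep only pairs $(t,c)$ satisfying \eqref{eq:adapted}. By Fubini's theorem we may also restrict to $t_v=t_v^0+\tau_ve_v$, with $t^0$ fixed and $|\tau_v|\lesssim r_v$. It suffices to bound the measure of the set of bad $\tau=(\tau_v)$ with respect to $\prod_{v\in S}d\tau_v/r_v$.

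At a place with $g_v>2$, we have $|f_v(t_v)|\lesssim(r/g_v)|\nabla f_v(t_v)e_v|$, and the right-hand side is non-zero. This condition is invariant under scaling $c$. By Lemma~\ref{le:small}(3), the witnesses on one line through the origin account for measure
\begin{equation}\label{eq:oneline}
\ll Q^{o(1)}/g .
\end{equation}
If $g\geq\theta^{1/2}m$, then Step I gives total measure $\ll\theta^{1/2}Q^{o(1)}$. Assume from now on that $g<\theta^{1/2}m$. Let $k$ be the dimension of the span of the witnesses that remain.

\smallskip
\textbf{Step III.} Suppose that $k\geq3$. We have $\nabla f_v=c_v|_E-c_v(\nu)\nabla\phi$, and
\[
\nabla\phi(t_v)=\nabla\phi(t_v^0)+\tau_v\nabla q(e_v)+O(r^2).
\]
Hence \eqref{eq:witness} gives
\[
c_v|_E=c_v(\nu)\nabla\phi(t_v^0)+c_v(\nu)\tau_v\nabla q(e_v)+O(g_v/r),\qquad c_v(\xi)=O(1/r).
\]
So $c_v$ lies in a fixed body with axes $r^{-3},r^{-2},g_v/r,\ldots,g_v/r$. By Lemma~\ref{le:lattice} the number of witnesses is
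\[
\ll\beta^kQ^5(gQ)^{k-2}\leq\theta^kg(g/Q)^{k-3}\ll\theta^3g .
\]
By \eqref{eq:oneline} the total measure is $\ll\theta^3Q^{o(1)}$.

\smallskip
\textbf{Step IV.} Suppose that $k\leq2$. We claim that, at each $v\in S$, the bad $\tau_v$ lie in a set of measure $\ll r(g_v/m_v)^{1/3}$. This is trivial unless $g_v/m_v$ is small, which for $v\notin S_0$ means less than $1$. Note that
\[
\|f_v\|_r\simeq\max\bigl(|f_v(t_v)|,\ r\|\nabla f_v(t_v)\|,\ r^2s|c_v(\nu)|\bigr).
\]
So $r^2s|c_v(\nu)|\simeq m_v$. As $r^3|c_v(\nu)|\leq1$, this forces $s=\|q\|$. Thus $r^2|c_v(\nu)q(e_v)|\simeq m_v$ by \eqref{eq:adapted}. As a polynomial in $T$,
\[
f_v(t_v^0+Te_v)=-c_v(\nu)q(e_v)(T-\tau_v)^2+O(g_v),
\]
where the error is measured in $\|\cdot\|_r$.

Take three bad values $\tau_v,\tau_v',\tau_v''$. Their witnesses are linearly dependent, and hence so are the three polynomials. The determinant of their coefficients of $1,T,T^2$ vanishes, which gives
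\[
|\tau_v-\tau_v'|\,|\tau_v-\tau_v''|\,|\tau_v'-\tau_v''|\lesssim r^3g_v/m_v .
\]
So the bad values lie in two balls of radius $O(r(g_v/m_v)^{1/3})$, as claimed. The total measure is $\ll(g/m)^{1/3}Q^{o(1)}\leq\theta^{1/6}Q^{o(1)}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:near}}
By Proposition~\ref{prop:bad}, with probability at least $Q^{-o(1)}$ the tuple $t$ is generic at every $v\in S$ and is not bad. Fix such a $t$. Put
\[
C_v=\{a\eta(t_v)+t'+b\nu:|a|\leq1,\ \|t'\|\leq\delta r^2/s,\ |b|\leq\delta r^3\}
\]
for $v\in S$, and $C_p=\Z_p^N$ otherwise. Let $\Lambda=V\cap\prod_pC_p$. The norm dual to $C_v$ is $\simeq n_v(\cdot;t)$. Hence the dual lattice of $\Lambda$ has first minimum $\gg\beta$ with respect to the polar body of $C_\infty$. By Mahler's transference theorem \cite[Chapter VIII]{Cassels}, $\Lambda$ has a basis contained in $O(\theta B)C_\infty$.

The points of $V+z$ lying in every $C_p$ form a coset of $\Lambda$. Such a point lies in $K_p(t)$, for $p\mid L$, exactly when its coordinate $a$ is a unit. Use the basis to identify the coset with $\Z^N$, and consider a cube of side $T=\lfloor Q^{\eps/4}\rfloor$. For square-free $d\mid L$, the points where $a$ is a non-unit at all $p\mid d$ form a coset of a sublattice of index $d$. The cube contains $T^N/d+O(T^{N-1})$ of them. By inclusion--exclusion, it contains $\gg T^NQ^{-o(1)}$ points that lie in every $K_p(t)$.

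Since $K_\infty(t)$ contains a translate of $\frac12BC_\infty$, a positive proportion of its volume can be filled with disjoint cubes of this kind. Therefore
\[
\#((V+z)\cap K(t))\gg Q^{-o(1)}B^N\prod_{v\in S}r_v^3(r_v^2/s_v)^{N-2}.
\]
A given vector lies in $K(t)$ with probability $\ll\prod_{v\in S}(r_v/s_v)^{N-2}$, because it determines $t_v+t'$. Averaging over $t$ proves the theorem. \qed

\section{Cubic exponential sums}\label{se:sums}

Let $\psi$ be the standard character of $\A/\Q$. For a subspace $W\subseteq V$ we normalise Haar measure so that $W(\A)/W$ has volume $1$. Fix a smooth radial function $w_0:\R^N\to[0,1]$, supported in the unit ball and equal to $1$ on the ball of radius $1/2$.

Given radii $h_v\in|\Q_v^\times|$, almost all equal to $1$, with $h=\prod h_v\geq2$, define
\[
w(x)=w_0(x_\infty/h_\infty)\prod_p1_{\|x_p\|\leq h_p}.
\]
For $\alpha\in\A$ put
\[
Y_v=\max(1,|\alpha_v|h_v^3),\qquad Y(\alpha)=\prod_vY_v,\qquad Y^*(\alpha)=\min_{\ell\in\Q}Y(\alpha-\ell).
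\]
Summing over the possible values of $\prod_pY_p$ shows that
\begin{equation}\label{eq:measure}
\vol\{\alpha\in\A:Y(\alpha)\leq Y\}\leq2Y^2h^{-3}.
\end{equation}
For $\ell\in\Q^\times$ the product formula gives $h^3\leq2Y(\alpha)Y(\alpha-\ell)$. Hence
\begin{equation}\label{eq:disjoint}
Y(\alpha)\leq h\ \Longrightarrow\ Y(\alpha-\ell)\geq h^2/2\ \ (\ell\neq0)\quad\text{and}\quad Y^*(\alpha)=Y(\alpha).
\end{equation}

\subsection{Estimates from the cubic part}
We use Weyl's inequality in Birch's form \cite[\S2 and Lemma 4.3]{Birch}. Let $\alpha\in\R$, let $g$ be a real polynomial of degree at most $2$, and let $1\leq K\leq h$. Then either the sum of $e^{2\pi i(\alpha F(x)+g(x))}$ over the integer points of a box with sides $O(h)$ is $\ll h^{N+\eps}K^{-N/4}$, or there are integers $\ell,\ell'$ with
\begin{equation}\label{eq:birch}
1\leq\ell\ll K^2,\qquad|\ell\alpha-\ell'|\ll K^2h^{-3}.
\end{equation}
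Birch states this for $g=0$. The first step of his proof, Weyl differencing, removes $g$, so the estimate is uniform in $g$.

\begin{lemma}\label{le:weyl}
Let $g$ be a polynomial over $\A$ of degree at most $2$. Let $z\in V(\A)$, and let $W\subseteq V$ have codimension $k$. Then
\begin{align}
\sum_{x\in V+z}w(x)\psi(\alpha F(x)+g(x))&\ll h^{N+\eps}Y^*(\alpha)^{-N/8},\label{eq:weyl}\\
\int_{z+W(\A)}w(x)\psi(\alpha F(x)+g(x))\,dx&\ll h^{N-k}Y(\alpha)^{k-N/8+\eps}.\label{eq:weylint}
\end{align}
\end{lemma}

\begin{proof}
After a rational dilation we have $h_p=1$ for all $p$. After changing $z$ and $\alpha$ by rational elements, which only alters $g$, both are integral at all $p$. The sum is now a smoothly weighted sum over $\Z^N$ whose phase has cubic part $\pm\alpha_\infty F$. For a reduced fraction,
\[
Y(\alpha-\ell'/\ell)=\max(\ell,\,h^3|\ell\alpha_\infty-\ell'|).
\]
Dirichlet's theorem gives $Y^*(\alpha)\ll h^{3/2}$. Taking $K$ to be a small multiple of $Y^*(\alpha)^{1/2}$ excludes \eqref{eq:birch}, and \eqref{eq:weyl} follows by partial summation.

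For \eqref{eq:weylint}, dilate the real variable so that $h$ becomes $h'=2Y(\alpha)$. This produces a factor $(h/h')^{N-k}$ and does not change $Y$. The new integral is an average of sums over translates of $W$. The indicator function of $W$ in $V$ is an average of additive characters, which can be absorbed into $g$. Now apply \eqref{eq:weyl} and \eqref{eq:disjoint}.
\end{proof}

By the \emph{density} of a polynomial $f$ with respect to a measure, we mean the density at $0$ of the image of that measure under $f$, understood as a lower limit if necessary. If the Fourier transform of the image is integrable, the density is the integral of that transform.

\begin{lemma}\label{le:goodprime}
Let $W\subseteq V$ have codimension $k\leq22$. Let $f$ be a polynomial over $\Z_p$ of degree $3$ on $W_p\cap\Z_p^N$, whose cubic part is a unit multiple of $F|_W$. Then its density with respect to the Haar probability measure is $1+O(p^{-2})$, with an implied constant depending only on $F$.
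\end{lemma}

\begin{proof}
Extend $f$ to $\Z_p^N$, keeping a unit multiple of $F$ as its cubic part. For $|\alpha|_p=p^j>1$, the mean of $\psi_p(\alpha f)$ is a normalised complete sum modulo $p^j$. Detect membership of $W$ modulo $p^j$ by characters, and apply Weyl's inequality with $h=p^j$ and $K$ a small multiple of $p^{j/2}$. The mean is $\ll p^{j(k-N/8+\eps)}\leq p^{-3j}$. Integrate over $\alpha\in\Q_p$.
\end{proof}

\subsection{Estimates from the Hessian}
Put $B_\infty=B$ and $B_p=1$. From now on we take $h_v=C_vB_vr_v$, where $C_v$ is a large constant for $v\in S_0$ and $C_v=1$ otherwise. Thus $h\asymp B/Q$ and $Q\leq h\ll Q^3$.

For $a\in\cA=\prod_{v\in S}\cA_v$, let $x_a\in V(\A)$ have components $a_v\xi_v$ for $v\in S$, and $0$ elsewhere. Define
\begin{align*}
\Sigma(\alpha;z)&=\sum_{x\in V+z}w(x-x_a)\psi(\alpha F(x)),\\
I(\alpha,c)&=\int_{V(\A)}w(x-x_a)\psi(\alpha F(x)-c(x))\,dx .
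\end{align*}
Poisson summation gives $\Sigma(\alpha;z)=\sum_{c\in V^*}I(\alpha,c)\psi(c(z))$.

For $v\in S$, let $\sigma_{j,v}$ be the maximum of $r_v$ and the $j$th largest singular value of $M(\xi_v)$. At a finite place, the singular values are the absolute values of the elementary divisors. Put
\[
\tau_{j,v}=\max(1,|\alpha_v|B_vh_v^2\sigma_{j,v})\quad(v\in S),\qquad\tau_{j,p}=Y_p\quad(p\notin S),\qquad\tau_j=\prod_v\tau_{j,v}.
\]
Then $\tau_1\geq\cdots\geq\tau_N$ and $Y(\alpha)\ll\tau_j\ll QY(\alpha)$. Let $D(\alpha)$ be the body with components
\[
D_v(\alpha)=\{M(\xi_v)x+u:\|x\|\leq|\alpha_v|B_vh_v,\ \|u\|\leq Y_v/h_v\},
\]
where the first term is omitted for $v\notin S$. Its axes are $\tau_{j,v}/h_v$. For $c\in V^*$ let $\kappa_v(c)$ be the norm of $c-\alpha\nabla F(x_a)$ with respect to $D_v(\alpha)$.

\begin{lemma}\label{le:poisson}
Suppose that $Y=Y(\alpha)\leq Q$. Let $\cC(\alpha)$ be the set of $c\in V^*$ with $\kappa_\infty(c)\leq Q^\eps$ and $\kappa_p(c)\lesssim1$ for all $p$, for suitable implied constants. Then
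\begin{enumerate}
\item $\sum_{c\notin\cC(\alpha)}|I(\alpha,c)|\ll1$;
\item $\#\cC(\alpha)\ll Q^{N\eps}\prod_j\max(1,\tau_j/h)$;
\item $I(\alpha,c)\ll h^N\prod_j(Y/\tau_j)^{1/2}$ for all $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $I=\prod_vI_v$. By duality there is $e\in V_v$ such that $|d(e)|\leq1$ for all $d\in D_v(\alpha)$, while $c'=c-\alpha\nabla F(x_a)$ satisfies $|c'(e)|=\kappa_v(c)$. In particular $\|e\|\leq h_v$. For $\|x\|\lesssim h_v$, formula \eqref{eq:taylor} shows that
\[
\alpha\nabla F(x_a+x)-\alpha\nabla F(x_a)\in O(1)D_v(\alpha).
\]
So the derivative of the phase in the direction $e$ is $-c'(e)+O(1)$, and its higher derivatives in that direction are $O(1)$. It follows that $I_p=0$ unless $\kappa_p(c)\lesssim1$. Integration by parts gives $I_\infty\ll_Ah_\infty^N\kappa_\infty(c)^{-A}$ for every $A$.

Lemma~\ref{le:lattice}, applied to differences, shows that for $K\geq1$ there are $\ll K^N\prod_j\max(1,\tau_j/h)$ vectors with $\kappa_\infty(c)\leq K$ and all $\kappa_p(c)\lesssim1$. This proves (1) and (2).

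For (3), the trivial bound suffices at $v\notin S$. At $v\in S$, let $J$ be the number of singular values exceeding $C'_vr$, where $C_v'$ is large for $v\in S_0$ and equals $1$ otherwise. For $j>J$ we have $\tau_{j,v}\lesssim Y_v$. Let $V'\subseteq V_v$ be the span of the first $J$ singular directions. Cauchy's inequality in the remaining variables gives
\[
|I_v|^2\lesssim h_v^{N-J}\int_{\substack{z\in V'\\\|z\|\lesssim h_v}}\Bigl|\int w_v(x+z)w_v(x)\,\psi_v\bigl(\alpha(F(x_a+x+z)-F(x_a+x))\bigr)dx\Bigr|\,dz .
\]
The inner phase is quadratic in $x$, with gradient $\alpha(2a_vM(\xi)z+O(h_v\|z\|))$. By the choice of $J$ the first term dominates. Hence the inner integral is
\[
\lesssim h_v^N\max(1,|\alpha|B_vh_v\|M(\xi)z\|)^{-N-1}.
\]
Integrating over $z$ gives $|I_v|^2\lesssim h_v^{2N}\prod_{j\leq J}\tau_{j,v}^{-1}$, and (3) follows.
\end{proof}

\section{The circle method}\label{se:circle}

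We study the weighted counting function
\[
\cN(a)=\sum_{x\in V,\ F(x)=0}w(x-x_a)=\int_{\A/\Q}\Sigma(\alpha;0)\,d\alpha .
\]

\subsection{The exceptional frequencies}
For $v\in S$ write $\sigma=\sigma_{10,v}$ and put
\[
D_v=\Bigl\{b\nabla F(\xi)+M(\xi)x+u:|b|\leq\frac1{h_vr\sigma},\ \|x\|\leq\frac1{h_v\sigma},\ \|u\|\leq\frac1{h_v}\Bigr\}.
\]
For $p\notin S$ let $D_p$ be the standard lattice. Let $\Gamma$ be the span of $V^*\cap Q^{0.52}D$, let $k=\dim\Gamma$, and let $W\subseteq V$ be the annihilator of $\Gamma$. These spaces do not depend on $a$.

Since $\sigma\geq r$, we may take as axes of $D_v$ the number $1/(h_vr^2)$, then $1/(h_vr)$ nine times, and then $1/h_v$. As $h\geq Q$, Lemma~\ref{le:lattice} gives
\[
1\leq H(\Gamma)\ll Q^{1+0.52k-\max(0,k-10)}.
\]
Therefore
\begin{equation}\label{eq:k}
k\leq22,\qquad H(W)=H(\Gamma)\ll Q^7 .
\end{equation}

For $m\in V/W$, let $J_v(m,a)\geq0$ be the density of $F$ on $m+W_v$ with respect to $w_v(x-x_a)\,dx$. Put
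\[
\cM(a)=\sum_{m\in V/W}\prod_vJ_v(m,a).
\]

\begin{theorem}\label{thm:circle}
Uniformly for $a\in\cA$ we have $\cN(a)=\cM(a)+O(h^{N-3}Q^{-2-1/20})$.
\end{theorem}

\begin{proof}
Consider
\begin{align*}
T(\alpha)&=\int_{W(\A)/W}\Sigma(\alpha;z)\,dz=\sum_{c\in\Gamma}I(\alpha,c)\\
&=\sum_{m\in V/W}\int_{m+W(\A)}w(x-x_a)\psi(\alpha F(x))\,dx .
\end{align*}
The last sum is finite, and each term is integrable in $\alpha$ by \eqref{eq:weylint} and \eqref{eq:measure}. So $\int_\A T(\alpha)\,d\alpha=\cM(a)$.

Put $Y_0=Q^{1/16}$. By \eqref{eq:disjoint}, the set $\{Y\leq Y_0\}\subseteq\A$ maps bijectively onto $\{Y^*\leq Y_0\}\subseteq\A/\Q$. We compare the two integrals in three ranges.

\smallskip
\textbf{Step I.} By \eqref{eq:weyl} and \eqref{eq:measure}, the integral of $|\Sigma(\alpha;0)|$ over $Y^*>Y_0$ is
\[
\ll h^{N-3+\eps}Y_0^{2-N/8}\ll h^{N-3}Q^{-2.2},
\]
since $N\geq301$. By \eqref{eq:disjoint} the same bound holds for the integral of $|T|$ over $Y_0<Y\leq h$.

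For $Y>h$ we use \eqref{eq:weylint}. A coset $m+W(\A)$ which meets the support of $w(x-x_a)$ meets the box with doubled real radius in measure $\gg h^{N-k}/H(W)$. The sum of these measures is an average number of points of translates of $V$ in that box, so it is $\ll h^N$. Hence $\ll h^kH(W)$ cosets contribute. By \eqref{eq:k}, the integral of $|T|$ over $Y>h$ is
\[
\ll h^{N-3}H(W)h^{k+2-N/8+\eps}\ll h^{N-3}Q^{-6}.
\]

\smallskip
\textbf{Step II.} Suppose that $Y\leq Y_0$ and $\tau_{10}>Q^{1/2}$. Lemma~\ref{le:poisson} bounds both $\Sigma(\alpha;0)$ and $T(\alpha)$ by a constant times
\[
1+h^NQ^{N\eps}\prod_{j=1}^N\max(1,\tau_j/h)(Y/\tau_j)^{1/2}.
\]
If $\tau_j>h$, the $j$th factor is $(\tau_jY)^{1/2}/h\ll YQ^{-1/2}\leq Q^{-7/16}$. If $\tau_j\leq h$, it is $\ll1$, and for $j\leq10$ it is at most $(Y_0Q^{-1/2})^{1/2}=Q^{-7/32}$. By \eqref{eq:measure} this range contributes
\[
\ll h^{N-3}Q^{1/8-70/32+N\eps}\ll h^{N-3}Q^{-2-1/20}.
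\]

\smallskip
\textbf{Step III.} Suppose that $Y\leq Y_0$ and $\tau_{10}\leq Q^{1/2}$. Both $\alpha\nabla F(x_a)$ and the elements of $D_v(\alpha)$ have norm $\lesssim\tau_{10,v}$ with respect to $D_v$. Let $c\in\cC(\alpha)$. For a suitable positive integer $\ell\ll\prod_p\tau_{10,p}$, the vector $\ell c$ lies in every $D_p$, and its norm with respect to $D_\infty$ is $\ll Q^\eps\tau_{10}$. Hence $\ell c\in Q^{0.52}D$, and so $c\in\Gamma$. Lemma~\ref{le:poisson}(1) now gives $\Sigma(\alpha;0)-T(\alpha)\ll1$. This completes the proof.
\end{proof}

\subsection{Estimates of local densities}
We apply \S\ref{se:near} to the space $W$ just constructed. Let $\mathbb E$ denote the average over $a\in\cA$.

\begin{proposition}\label{prop:density}
We have $\mathbb E\,\cM(a)\gg h^{N-3}Q^{-2-o(1)}$.
\end{proposition}

\begin{proof}
Let $v\in S$ and $\Pi=m+W_v$. We claim that
\begin{equation}\label{eq:local}
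\mathbb E\,J_v(m,a)\gg r\,(B_vr)^{-3}\vol(\Pi\cap\cG_v).
\end{equation}
Take $x=a'y\in\Pi\cap\cG_v$, with $a'\in\cA_v$ and $y$ as in Lemma~\ref{le:cell}. Let $\cB\subseteq\Pi$ be the ball of radius $B_vr$ about $x$, and put
\[
\mu=\max(r^3,\ r\|\nabla F(y)|_W\|).
\]
Genericity and Lemma~\ref{le:cell} give $\mu\gtrsim r^2\rho$. For $v\in S_0$ they also give $\mu\simeq r\|\nabla F(y)|_W\|$, because $\delta_v$ is small. Thus the polynomial $f(z)=F(y+z)$ on $W_v$ satisfies $\|f\|_r\simeq\mu$. Let $\tilde f$ be obtained from $f$ by rescaling the ball of radius $r$ to the unit ball and dividing by an element of absolute value $\mu$.

We check that $\tilde f$ has density $\gg1$ on the part of the unit ball corresponding to $\cB$. There are three cases.
\begin{itemize}
\item If $v\in S_0$, then $\tilde f$ has bounded coefficients, gradient $\gg1$ at $0$, and constant term $O(\max(\delta,r))$. The implicit function theorem applies.
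\item If $v=p\notin S_0$ and $\mu=r^3$, then Lemma~\ref{le:goodprime} applies.
\item If $v=p\notin S_0$ and $\mu>r^3$, then $\tilde f\equiv f_1+f_2\pmod p$, where $f_1$ is a non-zero linear form and $f_2$ is a quadratic form. This polynomial has $\gg p^{\dim W-1}$ non-singular zeros. That is clear if $f_2=0$. Otherwise each line through $0$ on which $f_1f_2$ does not vanish identically contains one besides $0$. Hensel's lemma applies.
\end{itemize}
Hence the density of $F$ on $\cB$ is $\gg\vol(\cB)/(B_v^3\mu)$.

On the other hand, $\vol(\cB\cap\cG_v)\ll\vol(\cB)r^3/\mu$. This is trivial if $\mu\lesssim r^3$. In general $\nabla F|_W$ varies by $O(B_v^2r\rho)$ on $\cB$, so the value of $\mu$ at any other point of $\cB\cap\cG_v$ is $\gtrsim\mu$. In the non-trivial case such a point therefore satisfies
\[
|F|\lesssim B_v^3r^3,\qquad\|\nabla F|_W\|\gtrsim B_v^2\mu/r .
\]
The bound follows from Lemma~\ref{le:small}(3), applied along coordinate lines.

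So the density of $F$ on $\cB$ is $\gg(B_vr)^{-3}\vol(\cB\cap\cG_v)$. Cover $\Pi\cap\cG_v$ by such balls with bounded overlap. By the choice of $h_v$, the weight $w_v(\cdot-a_v\xi)$ equals $1$ on $\cB$ whenever $|a_v-a'|\leq B_vr$. This has probability $\gg r$, and \eqref{eq:local} follows.

For $p\notin S$, Lemma~\ref{le:goodprime} gives $J_p(m,a)\geq(1-Cp^{-2})\vol((m+W_p)\cap\cG_p)$, with $C$ depending only on $F$. Multiplying over all places and summing over $m$, we obtain
\[
\mathbb E\,\cM(a)\gg Q^{-1-o(1)}h^{-3}\int_{W(\A)/W}\#((V+z)\cap\cG)\,dz .
\]
Theorem~\ref{thm:near} completes the proof.
\end{proof}

\section{The contribution from hyperplanes}\label{se:hyper}

For non-zero $c\in V^*$ and $v\in S$ put
\[
u_v=\min\Bigl(1,\frac{\|c\circ\eta\|_{r_v}}{r_v^2\|c\|_v}\Bigr),\qquad Z(c)=\prod_{v\in S}u_v^{-1}.
\]
Lemma~\ref{le:norm} gives $u_v\gtrsim r_v$ and
\begin{equation}\label{eq:Z}
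Z(c)\ll Q,\qquad\lambda(U)\ll Q^2\sup_c\frac{Z(c)}{H(c)} .
\end{equation}
The goal of this section is the following result.

\begin{theorem}\label{thm:hyper}
Suppose that $c=0$ is not the tangent hyperplane at a rational Eckardt point. Then $Z(c)\ll H(c)^{3/2}$. Moreover $Z(c)\ll H(c)^{1+\eps}$, unless $c=0$ is the tangent hyperplane at a rational point of a split curve having infinitely many rational points.
\end{theorem}

\subsection{Discriminants and minors}
For $x\in X$ let $\cW_x\subseteq V^*\otimes\overline\Q$ be the image of $M(x)$.

\begin{lemma}\label{le:minors}
Either $Z(c)\ll H(c)$, or $c$ is proportional to $\nabla F(x)$ for some $x\in X(\Q)$ with $\rank M(x)\leq3$. In the second case $H(c)\asymp H(x)^2$, and
\begin{equation}\label{eq:close}
d_v(x,\xi_v)\lesssim u_v,\qquad\|{\textstyle\bigwedge^3}M(x)\|_v\lesssim u_v\|x\|_v^3\qquad(v\in S).
\end{equation}
If the rank is $3$, then $Z(c)\ll H(x)^3/H(\cW_x)^2$.
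\end{lemma}

\begin{proof}
Consider a place with $u=u_v<1$. By Lemma~\ref{le:norm} we have $|c(\nu)|\simeq\|c\|$. Scale $c$ locally so that $c(\nu)=1$. Since $r\lesssim u$, we obtain
\begin{equation}\label{eq:contact}
|c(\xi)|\lesssim u^3,\qquad\|c|_E\|\lesssim u^2,\qquad\|q\|\lesssim u .
\end{equation}
The hyperplane $c=0$ consists of the vectors $a\xi+t+b\nu$ with $b=-ac(\xi)-c(t)$.

Suppose first that this hyperplane cuts $X$ smoothly. The discriminant of a cubic form in $n$ variables is an invariant of weight $e=3\cdot2^{n-1}$. Hence
\[
\Delta_v=\frac{|\disc F(z_1e_1+\cdots+z_ne_n)|_v}{\|e_1\wedge\cdots\wedge e_n\|_v^{e}}
\]
does not depend on the basis $(e_i)$ of $\ker c\otimes\Q_v$. A rational basis gives $\prod_v\Delta_v=H(c)^{-e}$, and an orthonormal basis gives $\Delta_v\lesssim1$. If $u<1$, then \eqref{eq:normal} and \eqref{eq:contact} show that $F=O(1)$ on the part of the hyperplane where $|a|\leq1/u$ and $\|t\|\leq1$. A basis adapted to this region gives $\Delta_v\lesssim u^e$. Hence $Z(c)\ll H(c)$.

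Now let $x\in X(\overline\Q)$ be a singular point of the section. Then $\nabla F(x)$ is proportional to $c$, so $H(c)\asymp H(x)^2$ by \eqref{eq:smooth}. At any place above $v$, write $x=a\xi+t+b\nu$, scaled to have norm $1$. From $c(x)=0$ we get $|b|\lesssim u^2$. From $\|\nabla F(x)|_E\|\lesssim u^2$ we get
\[
\|\nabla F(t)|_E\|\lesssim u\max(u,\|t\|).
\]
Choose $a'$ with $a'^2=-\nabla F(t)\nu$, so that $|a'|\lesssim\|t\|$. The linear form
\[
\nabla F(a'\xi+t)=a'^2\nabla F(\xi)+2a'M(\xi)t+\nabla F(t)
\]
vanishes at $\nu$, takes the value $q(t)$ at $\xi$, and has norm $\lesssim u\max(u,\|t\|)$ on $E$. By \eqref{eq:smooth} its norm is $\gtrsim\|t\|^2$. Therefore $\|t\|\lesssim u$, that is,
\[
x=a\xi+O(u).
\]
By \eqref{eq:contact}, the matrix $M(x)$ is within $O(u)$ of a bounded matrix of rank at most $2$. So $\|\bigwedge^jM(x)\|\lesssim u^{j-2}\|x\|^j$ for $j\geq2$. These bounds are trivial when $u=1$. In particular \eqref{eq:close} holds.

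If $\rank M(x)\geq4$, multiplying over all places gives
\[
1\leq H({\textstyle\bigwedge^4}M(x))\ll H(x)^4Z(c)^{-2}.
\]
If the section has a second singular point $x'$, then
\[
1\leq H(x\wedge x')\ll H(x)H(x')Z(c)^{-1}.
\]
In both cases $Z(c)\ll H(c)$. Otherwise $x$ is the only singular point, so it is rational, and $\rank M(x)\leq3$. If the rank is $3$, then $\bigwedge^3M(x)$ is a non-zero multiple of the tensor square of the Pl\"ucker vector of $\cW_x$. Hence $H(\cW_x)^2\ll H(x)^3Z(c)^{-1}$.
\end{proof}

\subsection{The locus where the Hessian has rank three}
Let $X_j$ be the closed set of $x\in X$ with $\rank M(x)\leq j$.

\begin{lemma}\label{le:dim}
We have $\dim X_j\leq j-2$.
\end{lemma}

\begin{proof}
Take a component of dimension $d$, and a general point $x$ of its affine cone. The map $\nabla F$ is finite, so $M(x)$ is injective on the $(d+1)$-dimensional tangent space to this cone. That space lies in $\ker\nabla F(x)$. Since $\ker M(x)\subseteq\ker\nabla F(x)$, the restriction of $M(x)$ to this hyperplane has rank at most $j-1$. Thus $d+1\leq j-1$.
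\end{proof}

Let $C\subseteq X_3$ be a geometrically irreducible curve over $\Q$ of degree $d$, whose normalisation $\widetilde C$ has genus $g$. By Lemma~\ref{le:dim}, $M(x)$ has rank $3$ at all but finitely many points of $C$. The spaces $\cW_x$ at these points extend to a subbundle $\cW\subseteq V^*\otimes\cO_{\widetilde C}$ of rank $3$. Write $\deg\cW=-d'$, so that $d'\geq0$.

\begin{proposition}\label{prop:curve}
Either $C$ is a split curve, or $2d'\geq d+2-2g$.
\end{proposition}

\begin{proof}
Let $\cQ=(V^*\otimes\cO)/\cW$. It is globally generated of degree $d'$, so each of its invertible subsheaves has degree at most $d'$. Differentiation of local sections gives an $\cO$-linear map
\[
\partial:\cW\longrightarrow\cQ\otimes\Omega_{\widetilde C}.
\]
The vectors $\nabla F(x)=M(x)x$ span a line subbundle $\cW_1\subseteq\cW$ of degree $-2d$. The derivative of $\nabla F(x)$ along the curve is $2M(x)x'$, which lies in $\cW$. So $\partial$ vanishes on $\cW_1$.

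Evaluation at $x$ gives a map $\cW\to\cO(1)$. It is surjective, since $(M(x)y)(x)=\nabla F(x)y$ and $\nabla F(x)\neq0$. Its kernel $\cW_2$ contains $\cW_1$, because $F(x)=0$. We have
\[
\deg(\cW_2/\cW_1)=d-d',\qquad\deg(\cW/\cW_2)=d .
\]
If $\partial\neq0$, then one of these two line bundles maps non-trivially to $\cQ\otimes\Omega_{\widetilde C}$. This gives $d-d'\leq d'+2g-2$, as required.

If $\partial=0$, then $\cW$ is a constant subspace of $V^*$. Let $V_2\subseteq V$ be its annihilator, which has codimension $3$. Let $V_1$ be the linear span of the cone over $C$. Both are defined over $\Q$, and $M(x)y=0$ for $x\in V_1$ and $y\in V_2$. A vector $x\in V_1\cap V_2$ has $\nabla F(x)=0$, so $V_1\cap V_2=0$ and $\dim V_1\leq3$.

If $\dim V_1=2$, then $C$ is a line and $F|_{V_1}=0$. For general $x\in C$, the space $V_1$ would then be a totally isotropic plane for the non-degenerate ternary form $M(x)$ on $V/V_2$. This is impossible. So $V=V_1\oplus V_2$, and \eqref{eq:taylor} gives $F=F|_{V_1}+F|_{V_2}$. The curve $C$ lies in the smooth plane cubic $F|_{V_1}=0$, so it is that split curve.
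\end{proof}

\subsection{Proof of Theorem \ref{thm:hyper}}
By Lemma~\ref{le:minors} we may assume that $c=\nabla F(x)$, where $x\in X(\Q)$ and $\rank M(x)=3$. Then
\[
Z(c)\ll H(x)^3H(\cW_x)^{-2},\qquad H(c)\asymp H(x)^2 .
\]
This proves the first assertion. For the second we may discard finitely many $x$. By Lemma~\ref{le:dim}, the others lie on finitely many geometrically irreducible curves $C\subseteq X_3$ over $\Q$, each having infinitely many rational points. By Faltings' theorem \cite{Faltings}, such a curve has $g\leq1$.

If $C$ is not split, Proposition~\ref{prop:curve} gives $d'\geq d/2$. On a curve, logarithmic heights are asymptotically proportional to degrees \cite[Proposition B.3.5]{HS}. Hence
\[
\log H(\cW_x)=(d'/d+o(1))\log H(x).
\]
So $H(\cW_x)^2\gg H(x)^{1-\eps}$, and $Z(c)\ll H(c)^{1+\eps}$. \qed

\section{Proof of the main theorems}\label{se:proofs}

\subsection{Proof of Theorem \ref{thm:cone}}
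We may assume that $\eps$ is small. Suppose first that $U$ is small. Theorem~\ref{thm:circle} and Proposition~\ref{prop:density} give
\[
\mathbb E\,\cN(a)\gg h^{N-3}Q^{-2-o(1)}.
\]
Every vector $x$ counted here is a non-zero integral zero of $F$, coprime to $L$. It satisfies $\|x\|_\infty\ll B$ and $d_v([x],\xi_v)\lesssim r_v$ for $v\in S$. Moreover $\mathbb E\,w(x-x_a)\ll Q^{-1+o(1)}$. So the number of such vectors is
\[
\gg h^{N-3}Q^{-1-o(1)}\gg B^{n-2}Q^{-(n-1)-o(1)}.
\]

Now let $U$ be arbitrary. Shrink $r_v$ by a large constant factor at each $v\in S_0$, obtaining a small ball $U'$. Then $\lambda(U')\ll\lambda(U)$. Indeed, at $v\in S_0$ either Lemma~\ref{le:norm} applies to both balls, or $r_v\gg1$ and $\|c\|_{U',v}\gg\|c\|_v$. Apply the previous paragraph to $U'$, with $\eps/2$ in place of $\eps$ and a small constant multiple of $B$ in place of $B$. The resulting vectors satisfy $[x]\in U$ and $\|x\|_\infty\leq B$. \qed

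\subsection{Proof of Theorem \ref{thm:main} -- The upper bounds}
After shrinking $U$ by a bounded factor, we may assume that it is small and that $Q$ is large. We always have $\lambda(U)\ll Q^3$. If there is no rational Eckardt point, then Theorem~\ref{thm:hyper} and \eqref{eq:Z} give
\[
Z(c)/H(c)\ll Z(c)^{1/3}\ll Q^{1/3},
\]
so $\lambda(U)\ll Q^{7/3}$. In case (3) they give $\lambda(U)\ll Q^{2+\eps}$. Now apply Theorem~\ref{thm:cone}.

\subsection{Proof of Theorem \ref{thm:main} -- The lower bounds}
A cubic form in at least ten variables has a non-trivial zero over every $\Q_v$. So $X(\A)\neq\varnothing$, and $X(\Q)\neq\varnothing$ by Theorem~\ref{thm:cone}. The set $X(\R)$ lies in no hyperplane. By compactness there is a constant $R_1$ such that every hyperplane is disjoint from some ball of radius $1/R_1$ in $X(\R)$.

Let $x$ be a primitive integral zero of $F$ and put $c=\nabla F(x)$. Let $L$ be a multiple of a fixed large power $L_0$ of the product of the primes in $S_0$. Take $\xi_p=x$ for all $p$, and let $U_\infty$ be a ball of radius $1/R_1$ disjoint from $c=0$. Then $Q\asymp L$. By \eqref{eq:obstruction} and Lemma~\ref{le:norm}, every rational point $P\in U$ satisfies
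\begin{equation}\label{eq:lower}
H(P)\gg\frac{L^2}{H(x)^2}\prod_{p\mid L}s_p^{-1}.
\end{equation}
Fixing $x$ and letting $L\to\infty$ gives $\kappa(X)\geq2$. If $x$ is an Eckardt point, then $s_p=|L|_p$, and we get $\kappa(X)\geq3$.

Finally suppose that we are in case (2). Let $C$ be a split curve with infinitely many rational points, and let $\mathfrak h$ be the Hessian determinant of its ternary form $G$. For $x\in C$, the matrix $\bigwedge^3M(x)$ is $\mathfrak h(x)$ times a fixed non-zero rational matrix. With a rational point as origin, $C(\R)$ is a compact one-dimensional Lie group. The infinite subgroup $C(\Q)$ is dense in its identity component. So infinitely many primitive $x\in C(\Q)$ stay away from the finitely many zeros of $\mathfrak h$ on $C(\R)$, and satisfy $|\mathfrak h(x)|\asymp H(x)^3$.

For such an $x$, let $L$ be $L_0$ times the greatest common divisor of the entries of $\bigwedge^3(2M(x))$. Then $L\asymp H(x)^3$. In the coordinates of \S\ref{se:setup}, $M(x)$ is the orthogonal sum of a hyperbolic plane and $q$. Hence $\|q\|_p\lesssim\|\bigwedge^3M(x)\|_p$, and so $\prod_{p\mid L}s_p\ll1/L$. Now \eqref{eq:lower} gives
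\[
H(P)\gg L^3/H(x)^2\asymp Q^{7/3}.
\]
Thus $\kappa(X)\geq7/3$. \qed

\appendix
\section{Rational approximations on cubic hypersurfaces}

Let $v$ be a place and let $\xi\in X(\Q_v)$. For a dense open subset $X'\subseteq X$, let $\alpha^v(\xi,X')$ be the infimum of those $\gamma>0$ for which $d_v(P,\xi)^\gamma H(P)<1$ has infinitely many solutions $P\in X'(\Q)$. This is the approximation constant of McKinnon and Roth \cite{MR}. As in \cite[Appendix]{HSS}, the \emph{essential constant} $\alpha^v_{\mathrm{ess}}(\xi)$ is its supremum over $X'$. McKinnon \cite{McK} computed $\alpha^v(\xi,X)$ at rational points of smooth cubic hypersurfaces containing a rational line. Our results give the essential constant. They also show that the exponent $7/3$ cannot be seen at finitely many places.

\begin{theorem}
Let $n\geq300$.
\begin{enumerate}
\item Suppose that $X$ has no rational Eckardt point, and fix a finite set of primes. Every adelic ball with $L$ composed of these primes contains a rational point of height $\ll Q^{2+\eps}$, with a constant that may depend on the set.
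\item If $\xi$ is a rational Eckardt point, then $\alpha^v_{\mathrm{ess}}(\xi)=3$. Every other $\xi\in X(\Q_v)$ has $\alpha^v_{\mathrm{ess}}(\xi)\leq2$, with equality if $\xi$ is rational.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $U$ is small and that $S$ is fixed. Let $c=\nabla F(x)$ be as in the second case of Lemma~\ref{le:minors}, where $x$ lies on a split curve and is not an Eckardt point. By \eqref{eq:close},
\[
Z(c)\ll\prod_{v\in S}\frac{\|x\|_v^3}{|\mathfrak h(x)|_v}.
\]
Siegel's theorem \cite[Theorem IX.3.1]{Sil} says that, on a curve of genus one, the $v$-adic distance from a rational point $x$ to a fixed algebraic point other than $x$ is $\gg H(x)^{-\eps}$. Applying this to the zeros of $\mathfrak h$ gives $Z(c)\ll H(c)$. Now (1) follows from Theorem~\ref{thm:hyper}, \eqref{eq:Z} and Theorem~\ref{thm:cone}.

For (2), fix $X'$, from which we may remove $\xi$ if it is rational. Fix a ball contained in $X'$ at a place other than $v$, and let the radius about $\xi$ at $v$ tend to $0$. We always have $\lambda(U)\ll Q^3$. If $\xi$ is not a rational Eckardt point, then \eqref{eq:close} shows that the finitely many tangent hyperplanes at such points have $Z(c)\ll_\xi1$. The argument for (1) then gives $\lambda(U)\ll Q^{2+\eps}$. Theorem~\ref{thm:cone} yields the upper bounds.

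If $\xi$ is rational, let $X'$ be the complement of its tangent hyperplane. By \eqref{eq:normal} and the product formula, every $P\in X'(\Q)$ satisfies $H(P)\gg d_v(P,\xi)^{-2}$. At an Eckardt point it satisfies $H(P)\gg d_v(P,\xi)^{-3}$. This gives the lower bounds.
\end{proof}

\end{document}
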